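# Motivic pullbacks for Lagrangians on (−1)-shifted symplectic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the Donaldson–Thomas sheaf of a (−1)-shifted symplectic derived Artin stack, as nearby cycles on its deformation to the normal bundle. The formula uses no charts and makes sense over the motivic sphere spectrum. From it we deduce Joyce's conjecture in motivic stable homotopy theory: every Lagrangian correspondence induces a morphism between these objects, compatibly with composition and products. We give two applications: critical pullbacks in algebraic K-theory, and in every other motivic cohomology theory, for targets that are not critical loci; and motivic Hall algebras of 3-Calabi–Yau categories.

## 1. Introduction

A *(−1)-shifted symplectic stack* [PTVV] is a derived stack $X$ modelled locally on derived critical loci $\mathbf{Crit}(\phi)$. Moduli stacks of objects in 3-Calabi–Yau categories are the main examples. Lagrangians on such stacks come from Calabi–Yau 4-folds relative to a divisor, from gauged linear sigma models, and from extensions of objects. Joyce conjectured that Lagrangian correspondences act on vanishing cycles, compatibly with composition ([JS, Conj. 1.1], [AB]).

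Two forms of the conjecture are known. Cao–Toda–Zhao [CTZ] construct a pullback in K-theory, with 2 inverted, when the target is a global critical locus; see also Choa–Oh [CO]. They ask for an extension to general targets. Khan–Kinjo–Park–Safronov treat general targets for constructible sheaves, in the sequel to [KKPS] that is used in [DHKSV]. The sheaf in that setting is glued from charts by means of the perverse t-structure [BBDJS]. No such tool is available for K-theory, cobordism or motives.

We prove the conjecture for general targets in the motivic stable homotopy category $\mathrm{SH}$, by replacing gluing with a formula. The construction has the following features:

- It needs no global chart, resolution, quasi-projectivity or Deligne–Mumford hypothesis, and it inverts no prime.
- It is defined over the sphere spectrum, so it applies to all motivic cohomology theories at once and commutes with maps between them.
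- A Lagrangian class is the unique extension of an identity map. The composition law follows from this uniqueness.

### 1.1. Definition of the Donaldson–Thomas motive

Let $D_X\to\mathbb A^1$ be the deformation to the normal bundle of $X\to\mathrm{pt}$. Its fibre over $t\ne0$ is a point, and its fibre over $0$ is the total space $N_X$ of $\mathbb T_X[1]$. The symplectic form defines a $\mathbb G_a$-torsor $P_X\to D_X$ with a section $\sigma$ over $t\neq0$ (§4.1). Let $\mathcal W(X)$ be the quotient of $\mathrm{SH}(P_X|_{N_X})$ by the objects pulled back from $N_X$. We define

$$\Phi_X:=\Psi(\sigma_!1)\in\mathcal W(X),\tag{1.1}$$

where $\Psi$ denotes nearby cycles at $t=0$. Write $\mathcal E(X)$ for the category of exponential motives on $X$. It contains the monodromic vanishing cycles $\varphi_\phi$ of any function on $X$ (§2).

**Theorem 1.1** (Theorems 3.2, 5.1, Proposition 5.3). *Let $X$ be a (−1)-shifted symplectic derived Artin stack.*

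1. *Every Lagrangian $\Lambda\to\mathbb T_X[1]$ defines an equivalence $\int_\Lambda\colon\mathcal W(X)\to\mathcal E(X)$. Such Lagrangians exist locally.*
2. *If $X=\mathbf{Crit}(\phi)$ for a function on a smooth stack $B$, and $\Lambda=\mathbb T_B^\vee|_X$, then $\int_\Lambda\Phi_X\cong\varphi_\phi$.*
3. *On any Darboux chart of $X$, the object $\Phi_X$ corresponds to the vanishing cycles of the chart, up to an invertible twist.*

Thus $\mathcal W(X)$ is a twisted form of $\mathcal E(X)$. We call a trivialization of the twist a *motivic orientation* (Definition 3.3). It turns $\Phi_X$ into an object $\varphi_X\in\mathcal E(X)$.

### 1.2. Lagrangian classes and their properties

**Theorem 1.2** (Theorem 4.3, Corollary 4.4, Proposition 5.4). *A Lagrangian correspondence $X_1\xleftarrow{f}M\xrightarrow{g}X_2$ determines a functor $T_M\colon\mathcal W(X_1)\to\mathcal W(X_2)$ and a morphism*

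$$[M]\colon T_M\Phi_{X_1}\to\Phi_{X_2}.$$

*These are compatible with identities, composition and products. Given motivic orientations of $X_1$ and $X_2$, the class takes the form*

$$g_!(\ell_M*f^*\varphi_{X_1})\to\varphi_{X_2}$$

*for an invertible object $\ell_M\in\mathcal E(M)$. On a Joyce–Safronov local model it is given by pullback of vanishing cycles.*

With rational coefficients, the usual orientations remove the twists.

**Theorem 1.3** (§6). *For rational motives, a square root of $K_X$ determines a motivic orientation. On $\mathbf{Crit}(\phi)$ with the square root $K_B$, it gives $\varphi_X\cong\varphi_\phi*\mathbb L^{-\dim B/2}$. An oriented Lagrangian correspondence gives a morphism of motives*

$$g_!f^*\varphi_{X_1}*\mathbb L^{-\operatorname{vdim}M/2}\to\varphi_{X_2}.$$

The half Lefschetz object $\mathbb L^{1/2}$ has Betti realization $\mathbb Q[-1]$, so this is the shape predicted by Joyce.

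### 1.3. Applications

For any $R\in\mathrm{SH}(\mathbb C)$ we obtain critical pullbacks in $R$-cohomology (§7.1). For $R=\mathrm{KGL}$ these are K-theoretic pullbacks for global targets. On a critical locus, matrix factorizations define classes in their domain.

For a 3-Calabi–Yau category, $\Phi$ is an associative algebra for the Hall product (§7.2). This needs no orientation data.

### Related works and future directions

The deformation space with its potential $\phi/t^2$ comes from Park [Pa] and [CTZ]; see also [CS]. Behind $P_X$ lies Joyce's observation that a potential is intrinsic modulo the square of the critical ideal. Exponential motives are due to Kontsevich–Soibelman [KS] and Gallauer–Pepin Lehalleur [GP]. Section 3 is a version, for perfect complexes, of the geometric Weil representation of Deligne and Lafforgue–Lysenko [LL]. Kinjo [Ki] constructed virtual classes from vanishing cycles and the Fourier transform. Earlier gluing results beyond perverse sheaves include [BJM], in a Grothendieck ring, and [HHR], up to isotopy. To our knowledge, formula (1.1) and Theorems 1.1–1.3 are new.

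We do not construct the matrix factorization asked for in [JS, Conj. 1.2]. We compare our classes with earlier ones only through the formulas of §5. We do not claim global identifications with the sign conventions of [BBDJS], [KKPS] or [CTZ].

### Notations and conventions

Stacks are derived Artin stacks locally of finite presentation over $\mathbb C$. Higher stacks are allowed. Atlases are required to have Nisnevich-local sections, which is no restriction for 1-stacks [CD]. "Locally" means on such an atlas.

We use the six operations on $\mathrm{SH}$ for these stacks [Kh]. They depend only on reduced classical truncations.

A perfect complex and its total space have the same name, and $\pi$ denotes the projection. Put $\mathbb L=1(-1)[-2]$. If $F$ lies in degrees $\le0$, then $\mathbb L^F:=\pi_!1$ is invertible and locally isomorphic to $\mathbb L^{\operatorname{rk}F}$. For an $F$-torsor $\lambda$, homotopy invariance says that $\lambda^*$ is fully faithful and $\lambda_!\lambda^*\cong\mathbb L^F\otimes-$.

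## 2. Exponential motives

### 2.1. Twisted categories

Let $p\colon P\to Y$ be a $\mathbb G_a$-torsor. Define $\mathcal E(Y,P)$ as the quotient of $\mathrm{SH}(P)$ by the image of $p^*$. If $p_\sharp$ is the left adjoint of $p^*$, the projector

$$\Pi=\operatorname{fib}(\mathrm{id}\to p^*p_\sharp)$$

identifies this quotient with $\ker p_!$. We write $\mathcal E(Y)$ when $P=Y\times\mathbb A^1$, and call the fibre coordinate $b$.

For $f\colon Y'\to Y$, the symbols $f^*$ and $f_!$ refer to the map $f^*P\to P$. Both preserve the image of $p^*$ and the kernel of $p_!$, so they commute with $\Pi$. The same holds for the convolution

$$*\colon\mathcal E(Y,P)\times\mathcal E(Y,P')\to\mathcal E(Y,P+P'),$$

defined by $!$-pushforward along addition. Hence base change, the projection formula, localization, homotopy invariance and descent pass from $\mathrm{SH}$ to $\mathcal E$.

For a function $u$ on $Y$, let $e^u$ be the pushforward of $1$ along its graph. We use this symbol both in $\mathrm{SH}(Y\times\mathbb A^1)$ and in $\mathcal E(Y)$. We have $e^u*e^v=e^{u+v}$, and $e^0$ is the unit.

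**Lemma 2.1.** *Let $F$ be a vector bundle on $Y$, and let $\xi$ be a section of $F^\vee$ with zero locus $z\colon Z\to Y$. Then $\pi_!e^\xi\cong z_!z^*\mathbb L^F$ in $\mathcal E(Y)$.*

*Proof.* Off $Z$, the map $\xi\colon F\to Y\times\mathbb A^1$ is a torsor under $\ker\xi$. So $\xi_!1$ is pulled back from $Y$ there, and it vanishes in $\mathcal E$. Now apply localization. ∎

### 2.2. Nearby and vanishing cycles

We recall Ayoub's nearby cycles [Ay]. Let $C$ be the pushforward of $1$ along $\mathbb G_m\to\mathrm{pt}$. Its pullback to $\mathbb G_m$ has two algebra maps to $1$: the counit and evaluation at $t=1$. Put

$$\mathcal U=1\otimes_C1,\qquad\mathcal A=\operatorname{colim}_n[n]_*\mathcal U,$$

where $[n]$ is the $n$-th power map and the integers are ordered by divisibility. Then $\mathcal A$ is a commutative algebra on $\mathbb G_m$, and $\mathcal A\cong[2]_*\mathcal A$.

For a stack over $\mathbb A^1$, let $j$ and $i$ be the inclusions of $\{t\ne0\}$ and $\{t=0\}$. Set

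$$J(\mathcal F)=j_*(\mathcal A\otimes\mathcal F),\qquad\Psi=i^*J.$$

We use four properties.

- **(N1)** A morphism $\mathcal G\to J(\mathcal F)$ is the same as a morphism $j^*\mathcal G\to\mathcal A\otimes\mathcal F$. We call the former the *extension* of the latter.
- **(N2)** $J$ commutes with smooth pullback and with proper representable pushforward.
- **(N3)** $J$ commutes with tensoring by objects of $\mathrm{SH}(\mathbb C)$.
- **(N4)** On $\mathbb A^1$ itself, $\Psi(1)=1$.

The first two are adjunction and base change. The third holds because $j_*$ preserves colimits and $\mathrm{SH}(\mathbb C)$ is generated by dualizable objects. For the fourth, $i^*j_*1=C$ gives $i^*j_*\mathcal U=C\otimes_C1=1$. Moreover $[n]$ is finite on $\mathbb A^1$ with one point over $0$, so each term of the colimit contributes $1$.

**Definition 2.2.** The *monodromic vanishing cycles* of a function $\phi$ on a smooth stack $B$ are

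$$\varphi_\phi:=\Pi\Psi(e^{\phi/t^2})\in\mathcal E(B).$$

Since $\mathcal A\cong[2]_*\mathcal A$, replacing $t^2$ by $t$ gives the same object. It is therefore Verdier's specialization of the graph of $\phi$, modulo constant objects. Its rational Betti realization is the usual vanishing cycle complex with its monodromy [Ve, Ay2].

## 3. Gauss sums and the Stone–von Neumann theorem

### 3.1. Quadratic complexes

A *quadratic complex of degree* $n\in\{0,1\}$ on $S$ is a perfect complex $V$ with a section $q$ of $\operatorname{Sym}^2(V^\vee)[n]$ that induces $V\simeq V^\vee[n]$. For $n=0$, $q$ is a function on $V$. For $n=1$, it is a $\mathbb G_a$-torsor on $V$, and we write $\mathcal E(V,q)$ for the twisted category.

Near a point of a classical affine base, choose a complex of free modules representing $V$ that is minimal at the point, and a cocycle representing $q$. By minimality the cocycle is a perfect pairing near the point. So locally $(V,q)$ is *strict*: $V^i$ is dual to $V^{-n-i}$, compatibly with the differential. We write $V^{\ge m}$ and $V^{<m}$ for brutal truncations.

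**Lemma 3.1.** *For $(W,Q)$ of degree $0$, the Gauss sum $G(W):=\pi_!e^Q$ is invertible. If $W$ is strict with free terms, then $G(W)\cong G(W^0)\otimes\mathbb L^{\operatorname{rk}W^{<0}}$.*

*Proof.* Invertibility is local. If $W$ is a vector bundle, the form $Q(x)-Q(y)$ on $W\oplus W$ is hyperbolic in $x+y$ and $x-y$. Lemma 2.1 gives $G(W,Q)*G(W,-Q)\cong\mathbb L^W$.

Now let $W$ be strict. The map $W^{\ge0}\to W$ is a torsor under $W^{<0}[-1]$, and the truncation of $W^{\geq0}$ is $\ker(d\colon W^0\to W^1)$. So it suffices to show that the pushforward of $e^Q$ from $\ker d$ is $G(W^0)$.

By Lemma 2.1, this pushforward tensored with $\mathbb L^{W^{-1}}$ is the pushforward of $e^{Q(w)+\langle dw,v\rangle}$ from $W^0\oplus W^{-1}$. Since $Q(dv)=0$, the exponent equals $Q(w\pm dv)$. Translating $w$ gives $G(W^0)\otimes\mathbb L^{W^{-1}}$. ∎

### 3.2. Integration over a Lagrangian

Let $(V,q)$ have degree $1$. A *Lagrangian* is a map $\lambda\colon\Lambda\to V$ with a nullhomotopy of $\lambda^*q$ for which $\Lambda\to V\to\Lambda^\vee[1]$ is a fibre sequence. If $V$ is strict, then $V^{\ge0}$ is a Lagrangian.

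The torsor is trivialized on $\Lambda$, so we can define

$$\mathcal K_\Lambda=\lambda_!1\in\mathcal E(V,q),\qquad\int_\Lambda=\pi_!\lambda^*\colon\mathcal E(V,q)\to\mathcal E(S).$$

For two Lagrangians, the difference of the nullhomotopies makes $\Lambda\times_V\Lambda'$ a quadratic complex of degree $0$. Base change gives

$$\int_{\Lambda'}(\mathcal K_\Lambda*\pi^*\mathcal M)\cong G(\Lambda\times_V\Lambda')*\mathcal M.\tag{3.1}$$

**Theorem 3.2.** *For every Lagrangian $\Lambda$, the functors $\int_\Lambda$ and $\mathcal K_\Lambda*\pi^*(-)$ are equivalences.*

*Proof.* By descent we may assume that $V$ is strict. By (3.1) and Lemma 3.1, it suffices to show that $\int_\Lambda$ is fully faithful for $\Lambda=V^{\ge0}$. Indeed it is then an equivalence, and (3.1) gives the claim for every other Lagrangian.

*Step 1: two-term complexes.* Let $V=[H\colon F^\vee\to F]$, with $H$ symmetric, so that $\Lambda=F$. The torsor is the quotient of $F\times\mathbb A^1$ by the action

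$$v\cdot(\xi,b)=(\xi+Hv,\ b+c(\xi,v)),\qquad c(\xi,v)=\langle\xi,v\rangle+\tfrac12\langle Hv,v\rangle.$$

The first term of $c$ is the pairing $q$, and the cocycle identity forces the second.

Write $\int$ for $!$-pushforward. By base change, $\lambda^*\lambda_!\mathcal F$ is the integral of $e^{c(\xi,v)}*\mathcal F(\xi)$ over the locus $\xi'=\xi+Hv$, as a function of $\xi'$. Lemma 2.1 replaces this constraint by an integral over $w\in F^\vee$:

$$\lambda^*\lambda_!\mathcal F\otimes\mathbb L^F\cong\int_{\xi,v,w}e^{\langle\xi'-\xi-Hv,\,w\rangle+c(\xi,v)}*\mathcal F(\xi).$$

After the substitution $v=u+w$, the exponent becomes

$$\big(\langle\xi',w\rangle-\tfrac12\langle Hw,w\rangle\big)+c(\xi,u).$$

The variables separate. So $\lambda^*\lambda_!$ factors through $\mathcal M\mapsto k*\pi^*\mathcal M$, where

$$k(\xi')=\int_we^{\langle\xi',w\rangle-\langle Hw,w\rangle/2}.$$

As $\lambda$ is an $F^\vee$-torsor, $\lambda_!\lambda^*$ is an invertible twist. Hence $\lambda^*\cong k*\pi^*I'$ for some functor $I'$. Lemma 2.1 gives $\pi_!k\cong\mathbb L^F$, so $I'$ is an invertible twist of $I:=\int_\Lambda$. Thus $\lambda^*\cong AI$ for some functor $A$.

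By (3.1) there is a functor $K$ with $IK\cong\mathrm{id}$. Then $\lambda^*KI\cong AIKI\cong\lambda^*$. Since $\lambda^*$ is fully faithful, $KI\cong\mathrm{id}$.

*Step 2: the general case.* Put $V'=[V^{-1}\to V^0]$ and consider

$$V\leftarrow V^{\ge-1}\to V'.$$

The two torsors agree on $V^{\ge-1}$. The left map is a torsor under a complex in degrees $\le0$, so pullback along it is fully faithful. The right map is a closed immersion, so pushforward along it is fully faithful. Their composite, followed by the equivalence of Step 1, is $\int_\Lambda$. ∎

**Definition 3.3.** A *motivic orientation* of $(V,q)$ is an object $\mathcal K\in\mathcal E(V,q)$ that is locally of the form $\mathcal K_\Lambda*\pi^*\ell$ with $\ell$ invertible.

By Theorem 3.2 and descent, $\mathcal K*\pi^*(-)$ is an equivalence. Any two motivic orientations differ by an invertible object of $\mathcal E(S)$. Every global Lagrangian provides one.

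**Lemma 3.4.** *Let $V_1\xleftarrow{\alpha}N\xrightarrow{\beta}V_2$ be a Lagrangian in $(V_1,-q_1)\oplus(V_2,q_2)$. Then $\beta_!\alpha^*$ sends motivic orientations to motivic orientations.*

*Proof.* It sends $\mathcal K_\Lambda$ to $\mathcal K_{\Lambda\times_{V_1}N}$, and $\Lambda\times_{V_1}N\to V_2$ is Lagrangian. ∎

## 4. The Donaldson–Thomas motive and Lagrangian classes

### 4.1. The torsor on the deformation space

For a derived scheme $T$ over $\mathbb A^1$, let $T_0\subset T_1$ be the derived zero loci of $t$ and $t^2$. For a morphism $Y\to B$, let $D_{Y/B}$ be the stack over $B\times\mathbb A^1$ whose $T$-points are the $B$-morphisms $T_0\to Y$. It is an Artin stack [HKR]. We omit $B$ when it is a point.

The following facts follow from the definition and infinitesimal lifting.

- $D_{Y/B}$ is $B\times\mathbb G_m$ over $t\neq0$. Over $t=0$ it is $N_{Y/B}=\mathbb T_{Y/B}[1]$.
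- $D$ preserves fibre products, smooth morphisms and atlases.
- If $Y\to A\to B$ with $A\to B$ smooth, then $D_{Y/A}\to D_{Y/B}$ is smooth.

An *exact 2-form of degree $-1$* on $Y\to B$ is a point of

$$\mathcal S(Y/B)=\operatorname{fib}\big(d\colon\Gamma(\mathcal O_Y)\to\Gamma(\mathbb T_{Y/B}^\vee)\big).$$

For $B=\mathrm{pt}$, closed 2-forms of degree $-1$ are equivalent to exact ones whose underlying function vanishes on $Y^{\rm red}$ (see [KPS, Prop. 3.2]). We always use this canonical exact structure. A symplectic form thus gives a point $s$, and a Lagrangian correspondence gives a homotopy $f^*s_1\simeq g^*s_2$. Accordingly, whenever we write $\mathbf{Crit}(\phi)$, we assume that $\phi$ vanishes on its reduction.

Let $s\in\mathcal S(Y/B)$ and let $T\to D_{Y/B}$ be a point. The square-zero extension $T_0\subset T_1$ is pulled back from $\mathbb C[t]/t^2\to\mathbb C$. Hence

$$\mathcal O_{T_1}=\operatorname{fib}\big(\mathcal O_{T_0}\xrightarrow{d}\mathbb T^\vee_{T_0/T}\simeq\mathcal O_{T_0}[1]\big).$$

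Pulling $s$ back to $T_0$ therefore gives a function $s_T$ on $T_1$. Define

$$P_s(T)=\{a\in\Gamma(\mathcal O_T)\text{ with a homotopy }a|_{T_1}\simeq s_T\}.$$

This is a $\mathbb G_a$-torsor on $D_{Y/B}$ for the action $b\cdot a=a-t^2b$. It is additive in $s$ and natural in $Y\to B$.

Over $t\ne0$ the scheme $T_1$ is empty, so $a=0$ defines a section $\sigma$. If $s$ comes from a function $\phi$ on $B$, then $a=\phi$ trivializes $P_s$. In that trivialization,

$$\sigma\text{ is the graph of }\phi/t^2.\tag{4.1}$$

**Lemma 4.1** (compare [Pa, §5.1]). *Up to a universal nonzero factor, $P_s|_{N_{Y/B}}$ is the torsor of the underlying 2-form of $s$, viewed in*

$$\Gamma(\wedge^2\mathbb T_{Y/B}^\vee[-1])=\Gamma(\operatorname{Sym}^2N_{Y/B}^\vee[1]).$$

*The identification is natural, and it respects the trivializations for $s\in\Gamma(\mathcal O_B)$.*

*Proof.* The construction is equivariant for the scaling of $t$, and the torsor has weight two. The weight two part of the derived functions on a total space is $\operatorname{Sym}^2$ of the dual complex [Mo, CS]. So the torsor and the 2-form are two natural transformations

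$$\operatorname{cofib}\big(\Gamma(\mathcal O_B)\to\mathcal S(Y/B)\big)\to\Gamma(\wedge^2\mathbb T^\vee_{Y/B})[-1].$$

By descent it is enough to compare them for affine $Y$ and $B$. There the source is left Kan extended from the projections $\mathbb A^{m+n}\to\mathbb A^m$.

On such a projection, the source lies in degrees $\le1$ with $H^1=\Omega^1/d\mathcal O$, and the target is $\Omega^2[-1]$. So the space of transformations is discrete, and a transformation is determined by the image of $x\,dy$ on $\mathbb A^2$. By homogeneity this image is $c\,dx\wedge dy$.

To see that $c\neq0$ for the torsor, take $Y=\{0\}\subset B=\mathbb A^1$. Then $x^2$ vanishes in $\mathcal S(Y/B)=\mathbb C[x]/x^2$, and $D_{Y/B}=\{x=tv\}$. The two resulting trivializations of the torsor differ by $x^2/t^2=v^2$, which is nonzero at $t=0$. ∎

For a symplectic $X$ we write $P_X=P_s$. By the lemma, $N_X$ is a quadratic complex of degree $1$. A Lagrangian correspondence $M$ gives a Lagrangian $N_M\to f^*N_{X_1}\oplus g^*N_{X_2}$ as in Lemma 3.4.

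### 4.2. Definition

**Definition 4.2.** Put

$$\mathcal J_X=J(\sigma_!1)\in\mathrm{SH}(P_X),\qquad\mathcal W(X)=\mathcal E(N_X,P_X),\qquad\Phi_X=\Pi\,i^*\mathcal J_X.$$

Given a motivic orientation $\mathcal K$ of $N_X$, define $\varphi_X\in\mathcal E(X)$ by $\Phi_X=\mathcal K*\pi^*\varphi_X$.

By (N4), $\Phi_{\rm pt}=1$. Theorem 1.1(1) is Theorem 3.2 for $V=N_X$.

Let $X_1\xleftarrow fM\xrightarrow gX_2$ be a Lagrangian correspondence. The homotopy $f^*s_1\simeq g^*s_2$ identifies the pullbacks of $P_{X_1}$ and $P_{X_2}$ to $D_M$. So we have a functor

$$T_M=(Dg)_!(Df)^*\colon\mathrm{SH}(P_{X_1})\to\mathrm{SH}(P_{X_2}).$$

It commutes with $j^*$, $i^*$ and $\Pi$.

Over $t\ne0$, all three deformation spaces equal $\mathbb G_m$, and the torsors and their sections agree. So $T_M$ is the identity functor there. By (N1), the identity of $\mathcal A\otimes\sigma_!1$ has a unique extension

$$T_M\mathcal J_{X_1}\to\mathcal J_{X_2}.\tag{4.2}$$

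The *Lagrangian class* $[M]\colon T_M\Phi_{X_1}\to\Phi_{X_2}$ is obtained by applying $\Pi i^*$ to (4.2).

Similarly, $D_{X\times Y}=D_X\times_{\mathbb A^1}D_Y$ and $P_{X\times Y}=P_X+P_Y$. The multiplication of $\mathcal A$ extends to a map $\mathcal J_X\boxtimes\mathcal J_Y\to\mathcal J_{X\times Y}$, where $\boxtimes$ is external convolution. It induces

$$m\colon\Phi_X\boxtimes\Phi_Y\to\Phi_{X\times Y}.$$

### 4.3. Functoriality

**Theorem 4.3.**

1. *The class of the identity correspondence is the identity.*
2. *If $M_{13}=M_{12}\times_{X_2}M_{23}$ is a composite of Lagrangian correspondences, then $T_{M_{13}}\cong T_{M_{23}}T_{M_{12}}$ and*
$$[M_{13}]=[M_{23}]\circ T_{M_{23}}[M_{12}].$$
3. *The maps $m$ are associative, commutative and unital, and*
$$m\circ([M]\boxtimes[M'])=[M\times M']\circ T_{M\times M'}(m).$$

*Proof.* We have $D_{M_{13}}=D_{M_{12}}\times_{D_{X_2}}D_{M_{23}}$, compatibly with the torsors. Base change gives $T_{M_{13}}\cong T_{M_{23}}T_{M_{12}}$, and this isomorphism is the identity over $t\neq0$. In the same way, $T_{M\times M'}$ sends external convolutions to external convolutions.

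Each asserted equation is now the special fibre of an equation between two morphisms into some $\mathcal J_X$. By (N1), it can be checked over $t\neq0$. There (1) and (2) say that identities compose to the identity, and (3) says that $\mathcal A$ is a commutative algebra. ∎

**Corollary 4.4.** *Let $\mathcal K_1,\mathcal K_2$ be motivic orientations of $X_1,X_2$. There is an invertible $\ell_M\in\mathcal E(M)$ such that $T_M$ corresponds to $g_!(\ell_M*f^*-)$. Under composition, $\ell_{M_{13}}$ is the convolution of the pullbacks of $\ell_{M_{12}}$ and $\ell_{M_{23}}$.*

*Proof.* Let $\alpha,\beta$ be the maps from $N_M$ to $f^*N_{X_1}$ and $g^*N_{X_2}$. By Lemma 3.4,

$$\beta_!\alpha^*f^*\mathcal K_1\cong g^*\mathcal K_2*\pi^*\ell_M$$

for a unique invertible $\ell_M$. The projection formula and base change give

$$T_M(\mathcal K_1*\pi^*\mathcal F)\cong\mathcal K_2*\pi^*g_!(\ell_M*f^*\mathcal F).$$

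The last assertion follows by applying the first display twice. ∎

## 5. Comparison with vanishing cycles

### 5.1. Stationary phase

Let $B$ be a smooth stack and $X=\mathbf{Crit}(\phi)$. The image of $s$ in $\mathcal S(X/B)$ comes from $\phi$, so $P_X$ is trivialized on

$$D_{X/B}=\{(x,\xi,t)\in T^*B\times\mathbb A^1:\ t\xi=d\phi(x)\}.$$

The special fibre is $\Lambda=\mathbb T_B^\vee|_X$. By Lemma 4.1, its isotropic structure is that of the Lagrangian fibration $X\to B$. So $\Lambda\to N_X$ is a Lagrangian.

**Theorem 5.1.** *The object $\varphi_\phi$ is supported on $X$, and there is a canonical isomorphism $\int_\Lambda\Phi_X\cong\varphi_\phi$.*

*Proof.* The map $D_{X/B}\to D_X$ is smooth. By (N2) and (4.1), the pullback of $\mathcal J_X$ is $J(e^{\phi/t^2})$. The projection $\rho\colon D_{X/B}\to B\times\mathbb A^1$ is an isomorphism over $t\neq0$. Extending the identity gives

$$\rho_!J(e^{\phi/t^2})\to J(e^{\phi/t^2}).\tag{5.1}$$

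Its special fibre is a map $\int_\Lambda\Phi_X\to\varphi_\phi$ in $\mathcal E(B)$, whose source is supported on $X$. We show that it is invertible.

*Step 1: reduction to the boundary.* We may pull back along a smooth map $U\to B$, where $U$ is affine with étale coordinates $x_1,\dots,x_n$. On truncations, $D_{X/B}\times_BU$ is closed in $T^*U\times\mathbb A^1$.

Let $\bar E=U\times\mathbb P^n$ be the projective completion of $T^*U$. Consider the closed subscheme

$$\Gamma=\{t\xi=d\phi,\ t^2b=\phi\}\subset\bar E\times\mathbb A^1_b\times\mathbb G_m,$$

and put $\mathcal G=\Psi(1_\Gamma)$. By (N2) and localization, the cone of our map is the pushforward of the restriction $\mathcal G_\infty$ of $\mathcal G$ to the hyperplane at infinity. It suffices to show that $\mathcal G_\infty$ is pulled back along the projection that forgets $b$. This condition is local on the hyperplane.

*Step 2: translation in $b$.* We work in the chart with coordinates $u=1/\xi_1$ and $y_k=\xi_k/\xi_1$ for $k>1$. Let $Y$ be the smooth scheme with coordinates $(x,u,y,b,t)$. Over $t\neq0$, the equations of $\Gamma$ are

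$$u\,\partial_1\phi=t,\qquad u\,\partial_k\phi=ty_k,\qquad t^2b=\phi.\tag{5.2}$$

Introduce a further coordinate $c$. There is an étale map $R\to Y\times\mathbb A^1_c$, an isomorphism over $\{tuc=0\}$, and a map $x'\colon R\to U$ with coordinates

$$(x_1+tuc,\ x_2,\dots,x_n),$$

such that $x'=x$ on $\{tuc=0\}$. To construct it, take the fibre product with $U\to\mathbb A^n$ and remove the non-diagonal components over $\{tuc=0\}$.

Taylor's formula gives regular functions $h_1,\dots,h_n,h$ on $R$ with

$$\partial_k\phi(x')=\partial_k\phi(x)+tuc\,h_k,\qquad\phi(x')=\phi(x)+tuc\,\partial_1\phi(x)+(tuc)^2h.$$

Let $p\colon R\to Y$ be the projection. On the open set where $1+u^2ch_1\neq0$, define $p'=(x',u',y',b',t)$ by

$$u'=\frac{u}{1+u^2ch_1},\qquad y'_k=\frac{y_k+u^2ch_k}{1+u^2ch_1},\qquad b'=b+c+u^2c^2h.$$

Substitution shows that the first two equations in (5.2) hold for $p'$ exactly when they hold for $p$. Given the first equation, the same is true of the third. Thus $p'^{-1}\Gamma=p^{-1}\Gamma$.

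Modulo $(t,u)^2$, the map $p'$ is the translation $b\mapsto b+c$. So $p'$ is smooth near $\{t=u=0\}$, and we shrink $R$ accordingly. By (N2), $p^*\mathcal G\cong p'^*\mathcal G$ on $\{t=0\}$. Restricting to $u=b=0$ gives

$$\mathcal G_\infty(x,y,c)\cong\mathcal G_\infty(x,y,0),$$

as required. ∎

**Remark 5.2.** By (N1), the maps (5.1) are compatible with étale maps of pairs $(B,\phi)$ and with external products. Let $(E,Q)$ be a nondegenerate quadratic vector space. Then $\mathbf{Crit}(Q)$ is a point, and Theorem 5.1 gives $\varphi_Q\cong0_!G(E)$. By unitality of $m$, the isomorphisms for $(B,\phi)$ and $(B\times E,\phi\boxplus Q)$ differ by the product map $\varphi_\phi\boxtimes\varphi_Q\to\varphi_{\phi\boxplus Q}$. Étale invariance and stabilization are the rules by which the sheaf of [BBDJS] is glued.

### 5.2. Darboux charts

A *Darboux chart* is a Lagrangian correspondence

$$X\xleftarrow fU\xrightarrow gY=\mathbf{Crit}(\phi),$$

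where $f$ is smooth, $\phi$ is a function on a smooth affine scheme, and $U$ is the derived zero locus of a map $Y\to\Omega\mathbb A^r$. The last condition says that $\mathcal O_U$ is obtained from $\mathcal O_Y$ by adjoining generators of degree $-2$. In particular, $U$ and $Y$ have the same truncation.

Every point of a 1-Artin $X$ lies in such a chart [BBBJ, Thm. 2.10]. The correspondence constructed there is Lagrangian near the point, since the chart is minimal at it.

**Proposition 5.3.** *The class of a Darboux chart is an isomorphism. Hence, for any motivic orientation of $X$, the object $f^*\varphi_X$ is an invertible twist of $\varphi_\phi$.*

*Proof.* We have $D_{\Omega\mathbb A^r}=\{(\xi,t):t\xi=0\}$, and $D_U\subset D_Y$ is the pullback of the closed subscheme $\xi=0$. So $Dg$ is a closed immersion, while $Df$ is smooth. By (N2), $T_U$ commutes with $J$, and (4.2) is invertible. Now apply Corollary 4.4 and Theorem 5.1. ∎

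This completes the proof of Theorem 1.1.

### 5.3. Lagrangians on derived critical loci

Let $M\to X=\mathbf{Crit}(\phi)$ be a Lagrangian, viewed as a correspondence from a point. Write $h\colon M\to B$ for the composite, $\rho\colon D_{M/B}\to B\times\mathbb A^1$ for the projection, and $W=N_{M/B}$.

On $D_{M/B}$ the torsor has two trivializations, one from $\phi$ and one from the Lagrangian structure. Their difference is a regular function $\bar\phi$. It equals $\phi/t^2$ for $t\ne0$, and it is the quadratic form of $W$ for $t=0$. This is the potential used in [CTZ, §4.2].

**Proposition 5.4.**

1. *The morphism $\mu_M:=\int_\Lambda[M]\colon h_!G(W)\to\varphi_\phi$ is the special fibre of the extension $\rho_!e^{\bar\phi}\to J(e^{\phi/t^2})$ of the unit of $\mathcal A$.*
2. *Suppose that $M$ is a Joyce–Safronov local model [JS]. That is, $p\colon A\to B$ is a smooth map of schemes with trivial relative tangent bundle of rank $n$, $(E,Q)$ is a nondegenerate quadratic vector space, $\tau\colon A\to E$ satisfies $Q\circ\tau=\phi\circ p$, and $M=\tau^{-1}(0)$. Then $\mu_M$ is the composite*
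$$p_!\tau^*\varphi_Q\otimes\mathbb L^{-n}\to p_!\varphi_{Q\circ\tau}\otimes\mathbb L^{-n}\cong p_!p^!\varphi_\phi\to\varphi_\phi.$$

*Proof.* (1) We have $D_{M/B}=D_M\times_{D_X}D_{X/B}$. Pull (4.2) back to $D_{X/B}$, push it to $B\times\mathbb A^1$, and compose with (5.1). Precompose with the unit $1\to j_*\mathcal A$, which is invertible at $t=0$. The result has special fibre $\mu_M$ and restricts to the unit over $t\neq0$. Now use (N1).

(2) The space $D_{M/A}=\{\tau(x)=te\}$ is a base change of $D_{0/E}$, and $\bar\phi$ pulls back to $Q(e)$ on it. The smooth map $r\colon D_{M/A}\to D_{M/B}$ equals $p$ over $t\ne0$. Over $t=0$ it is an affine space bundle, so the trace $r_!r^!\to\mathrm{id}$ is invertible there.

Both morphisms in (2) are therefore special fibres of maps $\rho_!r_!r^!e^{\bar\phi}\to J(e^{\phi/t^2})$. Over $t\neq0$, both are the trace of $p$. The trivializations of the tangent bundles of $r$ and $p$ differ by the factor $t$. This contributes $\langle t\rangle^n$, which acts as $1$ on $\mathcal A\cong[2]_*\mathcal A$. Conclude by (N1). ∎

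This completes the proof of Theorem 1.2.

## 6. Orientations with rational coefficients

In this section we replace $\mathrm{SH}$ by modules over rational motivic cohomology. These satisfy étale descent [CiD], and §3 applies unchanged. Put $\mathbb L^{1/2}=G(\mathbb A^1,x^2)$. By Lemma 3.1, $G(W)$ is étale locally isomorphic to $\mathbb L^{\operatorname{rk}W/2}$.

The definition of $\Pi$ gives a cofibre sequence

$$R\Gamma(S,\mathbb Q(-1))[-2]\to R\Gamma(S,\mathbb Q(0))\to\operatorname{End}_{\mathcal E(S)}(1).$$

The first term vanishes. So the automorphisms of $1$ form the discrete group of locally constant functions $S\to\mathbb Q^\times$. This has two consequences for objects locally isomorphic to $1$, or to a fixed $\mathcal K_\Lambda$. They glue by the ordinary cocycle condition. And equality of two isomorphisms between them can be tested at one point of each connected component.

A Lagrangian $\Lambda\to V$ gives a square root $\det\Lambda$ of $\det V$. An isomorphism of square roots $\det\Lambda\cong\det\Lambda'$ is the same as an orientation of $\Lambda\times_V\Lambda'$ (see [AB, §5]).

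**Theorem 6.1.** *A square root $o$ of $\det V$ determines a motivic orientation $\mathcal K_o$, compatibly with base change and direct sums. An isomorphism of square roots $\det\Lambda\cong o$ determines an isomorphism $\mathcal K_\Lambda\cong\mathcal K_o*\mathbb L^{\operatorname{rk}\Lambda/2}$.*

*Proof.* We can change the rank of a quadratic complex of degree $0$ by adding a constant oriented one, built from $(\mathbb C,x^2)$ and $\mathbb C[1]\oplus\mathbb C[-1]$. The same operation changes the rank of a Lagrangian. It multiplies $G$ and $\mathcal K_\Lambda$ by the corresponding power of $\mathbb L^{1/2}$. So we may work in rank zero throughout.

*Step 1: oriented complexes $W$ of degree $0$ and rank $0$ have a natural trivialization $G(W)\cong1$.*

Fix an oriented graded vector space $W^\bullet$ with a perfect symmetric pairing and Euler characteristic zero. The compatible differentials form a cone $\mathcal C$. By Lemma 3.1, $G$ is trivial on $\mathcal C$. Since $\mathcal C$ is connected, its trivializations form a $\mathbb Q^\times$-torsor. They are invariant under the connected group

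$$SO(W^0)\times\prod_{i>0}GL(W^i).$$

Adding an acyclic strict complex, with its canonical orientation, embeds $\mathcal C$ in a larger cone. The embedding is well defined up to this group, and it identifies the torsors of trivializations. These cones form a directed system that includes the one for $W^\bullet=0$. So the obvious trivialization for the zero complex determines one on every cone.

Étale locally, $W$ is pulled back from some $\mathcal C$. We check at a closed point that two presentations give the same trivialization. After adding acyclic complexes, they have the same ranks. Each is the orthogonal sum of its cohomology and an acyclic complex. So the given equivalence between them is the composite of a strict isometry and an automorphism of $(W,Q)$ that is the identity on cohomology.

Automorphisms of the latter kind are parametrized by the vector space $H^{-1}(\operatorname{Sym}^2W^\vee)$. By connectedness they act trivially on $G(W)$ and on orientations. The strict isometry then preserves orientations, so it lies in the connected group above. This proves Step 1.

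It also shows that every such $W$ over $\mathbb C$ is joined to the standard oriented zero complex by a connected family.

*Step 2: the cocycle condition.* Let $\Lambda,\Lambda'$ have rank zero, with an isomorphism of square roots. Step 1 and (3.1) give

$$\int_\Lambda\mathcal K_\Lambda\cong1\cong\int_\Lambda\mathcal K_{\Lambda'}.$$

By Theorem 3.2 this defines $\iota\colon\mathcal K_\Lambda\cong\mathcal K_{\Lambda'}$.

For three Lagrangians $\Lambda_0,\Lambda_1,\Lambda_2$ with compatible isomorphisms of square roots, the failure of the cocycle condition is a number that is locally constant in families. It equals $1$ when all the complexes are zero with standard orientations. We join any triple over $\mathbb C$ to that one.

Filter $V$ by putting $\Lambda_0$ in weight $1$ and $V/\Lambda_0$ in weight $-1$. For $k=1,2$, filter $\Lambda_k$ by putting $W_k=\Lambda_0\times_V\Lambda_k$ in weight $0$ and $\Lambda_k/W_k=V/\Lambda_0$ in weight $-1$. The nullhomotopy on $\Lambda_0$ makes $q$ a filtered form, and the other structures are then filtered too. The Rees construction gives a family over $\mathbb A^1$ with special fibre

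$$V=\Lambda_0\oplus\Lambda_0^\vee[1],\qquad\Lambda_k=W_k\oplus\Lambda_0^\vee[1].$$

This split triple depends only on the rank zero complex $\Lambda_0$ and the oriented complexes $W_1,W_2$. The first can be joined to zero by varying its differential, and the other two by Step 1. Hence the cocycle condition holds.

*Step 3: gluing.* Étale locally there are rank zero Lagrangians with $\det\Lambda\cong o$. By Step 2, the objects $\mathcal K_\Lambda$ glue to an object $\mathcal K_o$ with the stated property. Compatibility of $\iota$ with direct sums is again an equation between locally constant numbers, and it follows from the same connectedness. ∎

*Proof of Theorem 1.3.* Apply Theorem 6.1 to $V=N_X$, whose determinant is $K_X$.

For a critical locus, Step 1 gives $\int_\Lambda\mathcal K_\Lambda\cong\mathbb L^{\dim B}$, so $\int_\Lambda\mathcal K_o\cong\mathbb L^{\dim B/2}$. Theorem 5.1 then gives the formula for $\varphi_X$.

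For a correspondence, the functor $\beta_!\alpha^*$ of Corollary 4.4 has kernel $\mathcal K_{N_M}$. Since $\operatorname{rk}N_M=-\operatorname{vdim}M$, the orientation of $M$ gives

$$\mathcal K_{N_M}\cong(\bar{\mathcal K}_1\boxtimes\mathcal K_2)*\mathbb L^{-\operatorname{vdim}M/2},$$

where $\bar{\mathcal K}_1$ is the orientation for the form $-q_1$. The diagonal $\Delta$ of $N_{X_1}$ is an oriented Lagrangian of rank zero. So

$$\pi_!(\bar{\mathcal K}_1*\mathcal K_1)\cong\int_\Delta\mathcal K_\Delta\cong1.$$

Hence $\ell_M\cong\mathbb L^{-\operatorname{vdim}M/2}$. ∎

## 7. Examples and applications

### 7.1. Application I: critical pullbacks for global targets

Let $X$ have a motivic orientation, and let $R\in\mathrm{SH}(\mathbb C)$. Put

$$R^0_{\rm crit}(X)=\operatorname{Hom}_{\mathcal E(X)}(1,\varphi_X\otimes R).$$

A Lagrangian $f\colon M\to X$ is a correspondence from $X$ to a point, with structure map $g\colon M\to\mathrm{pt}$. Pulling back a class and composing with $[M]$ gives the *critical pullback*

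$$R^0_{\rm crit}(X)\to\operatorname{Hom}_{\mathcal E(\rm pt)}(g_!\ell_M,R).$$

The target is the Borel–Moore $R$-homology of $M$, taken in exponential motives and twisted by $\ell_M$. The Gauss sum $\ell_M$ plays the role of the spinor morphism in [CTZ].

The pullback commutes with every map $R\to R'$, in particular with the Chern character. By Theorem 1.3, it is defined in rational K-theory for every oriented $X$.

Theorem 4.3(2), applied to $\mathrm{pt}\leftarrow M_-\to X\leftarrow M_+\to\mathrm{pt}$, is a gluing formula. It expresses the class of the (−2)-shifted symplectic stack $M_-\times_XM_+$ as the composite of the classes of $M_-$ and $M_+$. It requires neither a Künneth formula nor a perfect pairing.

**Proposition 7.1.** *Let $\phi$ be a flat function on a smooth quasi-projective scheme $B$. Orient $X=\mathbf{Crit}(\phi)$ so that $\varphi_X=\varphi_\phi$. There is a natural homomorphism*

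$$K_0(\mathrm{MF}(B,\phi))\to\mathrm{KGL}^0_{\rm crit}(X).$$

*Proof.* Let $Z=\phi^{-1}(0)$, and let $\Gamma\cong B\times\mathbb G_m$ be the graph of $\phi/t^2$. By dévissage, a class in $G_0(Z)$ is a map $1_Z\to\mathrm{KGL}_B$.

Since $\Gamma\cap\{b=0\}=Z\times\mathbb G_m$, such a class gives a map $1_{Z\times\{0\}}\to e^{\phi/t^2}\otimes\mathrm{KGL}$ over $t\neq0$. Extending it and restricting to $t=0$ gives $1_Z\to\varphi_\phi\otimes\mathrm{KGL}$, by (N3). As $\varphi_\phi$ is supported in $Z$, we obtain a homomorphism

$$G_0(Z)\to\mathrm{KGL}^0_{\rm crit}(X),$$

which is linear over the Grothendieck ring of vector bundles on $Z$.

The class $[\mathcal O_Z]$ is the restriction to $\Gamma$ of the Thom class of $\{b=0\}$. Its image therefore factors through the constant object $\mathrm{KGL}_{B\times\mathbb A^1}$, which is zero in $\mathcal E(B)$. By linearity, every vector bundle on $Z$ maps to zero. The quotient of $G_0(Z)$ by these classes is $K_0(\mathrm{MF}(B,\phi))$ [CTZ, §3.3]. ∎

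### 7.2. Application II: motivic Hall algebras

Let $\mathfrak M$ be an open 1-Artin substack of the moduli of objects in a finite type 3-Calabi–Yau category, closed under extensions. Let $\mathfrak M^{(n)}$ be the stack of $n$-step filtrations with graded pieces in $\mathfrak M$.

The correspondences $\mathfrak M^n\leftarrow\mathfrak M^{(n)}\to\mathfrak M$ are Lagrangian, and both ways of composing $\mathfrak M^{(2)}$ with itself give $\mathfrak M^{(3)}$ as a Lagrangian correspondence [BD, KPS]. Hence

$$\mathcal F\star\mathcal G=T_{\mathfrak M^{(2)}}(\mathcal F\boxtimes\mathcal G)$$

is a product on $\mathcal W(\mathfrak M)$ with an associativity isomorphism.

**Theorem 7.2.** *The morphism*

$$[\mathfrak M^{(2)}]\circ T_{\mathfrak M^{(2)}}(m)\colon\Phi_{\mathfrak M}\star\Phi_{\mathfrak M}\to\Phi_{\mathfrak M}$$

*is associative.*

*Proof.* By Theorem 4.3, both triple products equal the map induced by $\Phi_{\mathfrak M}^{\boxtimes3}\to\Phi_{\mathfrak M^3}$, followed by $[\mathfrak M^{(3)}]$. ∎

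This is a counterpart, over the motivic sphere spectrum, of the cohomological Hall algebra of [KS, KPS]. It applies to coherent sheaves on every projective Calabi–Yau 3-fold. Orientation data enter only when one wants to remove the twist.
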